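\documentclass[leqno,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{times}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Kur}{\operatorname{Kur}}
\newcommand{\KS}{\operatorname{KS}}
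\newcommand{\MC}{\operatorname{MC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{ThmIntr}{Theorem}
\newtheorem{CorIntr}[ThmIntr]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\title[Murphy's law for holomorphic symplectic manifolds]
{Rigidity and Murphy's law for compact holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
The Kuranishi space of a compact K\"ahler holomorphic symplectic manifold is smooth and has positive dimension. We show that both properties fail completely without the K\"ahler condition. Every singularity defined over the algebraic numbers, reduced or not, is the Kuranishi space of a compact holomorphic symplectic manifold, and no smooth factor has to be added. In particular, there are rigid holomorphic symplectic manifolds, and there are rigid ones which are not infinitesimally rigid. All the examples fiber over one explicit eightfold with $h^{2,0}=1$ and $h^{1,1}=0$, which is a finite quotient of a nilmanifold with abelian complex structure.
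\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A holomorphic symplectic manifold is a connected complex manifold $X$ of positive dimension with a closed nondegenerate holomorphic two-form. When $X$ is compact and K\"ahler, much of its geometry is derived from its deformations. The symplectic form identifies $H^1(X,T_X)$ with $H^1(X,\Omega^1_X)$, so a K\"ahler class gives a nonzero first-order deformation, and by Bogomolov's theorem all deformations are unobstructed \cite{Bogomolov1978}. Thus the Kuranishi space $\Kur(X)$ is smooth of dimension $h^{1,1}(X)\ge1$.

Smoothness is known under weaker hypotheses. It holds if the Fr\"olicher spectral sequence degenerates at $E_1$, see \cite[Theorem~3.3]{ACRT}. Kurnosov and Verbitsky proved it under conditions on forms of degrees two and three, and verified these conditions for the non-K\"ahler manifolds of Guan and Bogomolov \cite{KV}. Some hypothesis is needed. Rollenske showed that complex parallelizable nilmanifolds are usually obstructed \cite{Rollenske2011}, and his examples include the product of the Iwasawa manifold with an elliptic curve, which is holomorphic symplectic. Further deformation phenomena on holomorphic symplectic nilmanifolds are described in \cite{BFLT}.

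For other classes of manifolds, deformation spaces are known to be arbitrarily singular. Vakil's form of Murphy's law states that every singularity of finite type over $\Z$ occurs, up to smooth factors, in the deformation space of a surface of general type \cite{Vakil}. The smooth factors matter. For instance, Morrow and Kodaira asked whether a Kuranishi space can be a nonreduced point \cite[p.~45]{MK}, and this was settled only much later, by Bauer and Pignatelli \cite{BP}; see also \cite{BBP}.

This leaves the problem of deciding which germs are Kuranishi spaces of compact holomorphic symplectic manifolds. To our knowledge it was open even for the reduced point, that is, no example with $h^{1,1}=0$ was known. We solve the problem for all germs defined over $\Qbar$.

\subsection{A rigid manifold}

Recall that a compact complex manifold $X$ is \emph{rigid} if all its small deformations are isomorphic to $X$, or equivalently if $\Kur(X)$ has dimension zero \cite[Theorem~2.3]{BC}. It is \emph{infinitesimally rigid} if $H^1(X,T_X)=0$.

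\begin{ThmIntr}\label{thm:rigid}
There is a compact holomorphic symplectic manifold $R$ of complex dimension eight with
\[
h^{1,0}(R)=0,\qquad h^{1,1}(R)=0,\qquad h^{2,0}(R)=1.
\]
In particular, $R$ is infinitesimally rigid.
\end{ThmIntr}

The manifold $R$ is the quotient of a three-step nilmanifold by a free action of $(\Z/4)^2$. Passing to invariants under a finite group removes most Dolbeault classes, but it cannot remove a form $x\wedge\bar x$ when $x$ is a holomorphic one-form transforming by a character. We choose structure equations for which these remaining forms are $\dbar$-exact, while a symplectic form is still closed.

\subsection{Prescribed Kuranishi spaces}

Our main result is the following.

\begin{ThmIntr}\label{thm:main}
Let $Z$ be a scheme of finite type over $\Qbar$ and let $z\in Z(\Qbar)$. There is a compact holomorphic symplectic manifold $X$ with $H^0(X,T_X)=0$ such that
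\[
\Kur(X)\simeq(Z_\C^{\mathrm{an}},z)
\]
as germs of possibly nonreduced complex spaces.
\end{ThmIntr}

Since no smooth factor appears, the theorem also answers the question of Morrow and Kodaira within the class of holomorphic symplectic manifolds.

\begin{CorIntr}\label{cor:artin}
For every finite-dimensional local $\Qbar$-algebra $A$ there is a rigid compact holomorphic symplectic manifold with Kuranishi space $\Spec(A\otimes_{\Qbar}\C)$. If $A\ne\Qbar$, this manifold is not infinitesimally rigid.
\end{CorIntr}

The field $\Qbar$ cannot be replaced by $\C$ in these statements, see Remark~\ref{rem:countable}.

The proof of Theorem~\ref{thm:main} depends on Theorem~\ref{thm:rigid}. Although $R$ has no holomorphic one-forms, its fundamental group maps onto $\Z$. A symplectic automorphism $g$ of a compact holomorphic symplectic manifold $F$ therefore defines a flat $F$-bundle $X\to R$. Under a condition on the eigenvalues of $g$, the deformations of $X$ are exactly the $g$-invariant deformations of $F$. We take for $F$ a nilmanifold built from a graded Lie algebra $\fa\ltimes\fb$ over a number field, and for $g$ the automorphism given by a general unit. Its invariant deformations are then the graded subalgebras close to $\fa$. Finally, a truncated Witt algebra allows us to write any system of polynomial equations as the condition for such a subspace to be a subalgebra.

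Several ingredients are well known. We compute the Dolbeault cohomology of $R$ from the forms that are invariant under both the nilpotent group and the finite group; this rests on \cite{CFGU,CF} and is the method applied to Bogomolov--Guan manifolds in \cite[Section~3.3]{KRO}. The description of deformations of nilmanifolds by invariant forms is developed in \cite{Rollenske2009,Rollenske2011}. Lattices and automorphisms obtained from graded Lie algebras and algebraic units are familiar from the theory of Anosov diffeomorphisms \cite{Lauret}, and the symplectic forms of Lemma~\ref{lem:cotangent} come from the classical cotangent construction, see \cite{MR}.

Two limitations should be noted. Our manifolds are aspherical, so the theorems say nothing about the simply connected case. Moreover, $\Kur(X)$ parametrizes all deformations of the complex structure, and we do not claim that the nearby fibers are again symplectic.

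\subsection{Organization of the paper}

Section~\ref{sec:prelim} states the results on nilmanifolds and deformation theory that we use. Section~\ref{sec:rigid} constructs $R$ and proves Theorem~\ref{thm:rigid}. Section~\ref{sec:bundles} determines the deformations of flat bundles over $R$, and Section~\ref{sec:graded} constructs their fibers. Section~\ref{sec:equations} produces the Lie algebra attached to a singularity and proves Theorem~\ref{thm:main}.

\section{Invariant forms and Kuranishi spaces}\label{sec:prelim}

This section fixes notation and recalls two reductions: from Dolbeault cohomology to invariant forms, and from the Kodaira--Spencer algebra to a small subalgebra. Products of differential forms are wedge products.

\subsection{Nilmanifolds}

Let $\fg_\Q$ be a finite-dimensional nilpotent Lie algebra over $\Q$, let $\fg=\fg_\Q\otimes\R$, and let $\exp\fg$ be the simply connected group. Subspaces of $\fg$ defined over $\Q$ are called rational. Let $\Lambda$ be the $\Z$-span of a basis of $\fg_\Q$. By the Baker--Campbell--Hausdorff formula,
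\begin{equation}\label{eq:lattice}
\exp(m\Lambda)\ \text{is a cocompact lattice in }\exp\fg\ \text{for all sufficiently divisible }m.
\end{equation}
An invariant complex structure on the quotient by a lattice is a decomposition $\fg_\C=\fg^{1,0}\oplus\fg^{0,1}$ into two conjugate subalgebras. We write $J$ for the corresponding endomorphism of $\fg$.

\begin{Thm}[\cite{CFGU,CF}]\label{thm:invariant}
Let $M$ be the quotient of $\exp\fg$ by a lattice contained in $\exp\fg_\Q$, with an invariant complex structure. Suppose that there are rational $J$-invariant ideals $0=\fg_0\subset\fg_1\subset\dots\subset\fg_s=\fg$ with $[\fg,\fg_j]\subset\fg_{j-1}$. Then the inclusion of the left-invariant forms into the Dolbeault complex of $M$ induces an isomorphism on cohomology in every bidegree.
\end{Thm}

In this situation the ideals $\fg_j$ present $M$ as an iterated holomorphic principal bundle with complex tori as fibers.

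\subsection{Deformations}

For a compact complex manifold $X$, let $\KS(X)=\mathcal A^{0,\bullet}(X,T_X)$ be its Kodaira--Spencer differential graded Lie algebra. For a differential graded Lie algebra $\cL$ and a local Artin $\C$-algebra $A$ with maximal ideal $\fm_A$, put
\[
\MC_\cL(A)=\{\varphi\in\cL^1\otimes\fm_A:\ d\varphi+\tfrac12[\varphi,\varphi]=0\}.
\]
We say that $\MC_\cL$ is \emph{represented by} an analytic germ $(Y,y)$ if it is isomorphic to the functor of local homomorphisms $A\mapsto\Hom(\cO_{Y,y},A)$.

\begin{Lem}\label{lem:comparison}
Let $\cL\to\KS(X)$ be a morphism of differential graded Lie algebras which is bijective on $H^0$ and $H^1$ and injective on $H^2$. If $\cL^0=0$ and $\MC_\cL$ is represented by $(Y,y)$, then $\Kur(X)\simeq(Y,y)$.
\end{Lem}

\begin{proof}
By \cite[Theorem~2.4]{GM1988}, such a morphism induces an isomorphism between the functors of Maurer--Cartan elements modulo gauge equivalence. For $\cL$ the gauge group is trivial. For $\KS(X)$, the completed local ring of $\Kur(X)$ is a hull of this functor \cite{GM1990}. By uniqueness of hulls, the two germs have isomorphic completed local rings. They are therefore isomorphic by Artin approximation \cite[Corollary~1.6]{Artin}.
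\end{proof}

If $M$ is a nilmanifold with invariant complex structure, the left-invariant elements
\[
\cI=\Lambda^\bullet(\fg^{0,1})^*\otimes\fg^{1,0}
\]
form a differential graded Lie subalgebra of $\KS(M)$. The Maurer--Cartan equation for $\varphi$ expresses that the graph of $\varphi\colon T^{0,1}\to T^{1,0}$ is involutive. Testing this on invariant vector fields gives, for $\varphi\in\cI^1\otimes\fm_A$,
\begin{equation}\label{eq:graph}
\varphi\in\MC_\cI(A)\iff\text{the graph of $\varphi$ is a Lie subalgebra of }\fg_\C\otimes A.
\end{equation}
Suppose that $M$ satisfies the hypothesis of Theorem~\ref{thm:invariant} and carries a left-invariant holomorphic symplectic form. Contraction with this form identifies $T_M$ with $\Omega^1_M$ and preserves left-invariance. Hence the inclusion $\cI\subset\KS(M)$ is then a quasi-isomorphism.

\section{A rigid holomorphic symplectic eightfold}\label{sec:rigid}

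We first write down the nilpotent Lie algebra and its finite group of symmetries. We then choose a discrete group for which the finite quotient is smooth, and compute its Dolbeault cohomology in low degrees.

\subsection{Structure equations}

Let $\fn$ be the real vector space of dimension sixteen with the complex structure whose $(1,0)$-forms have basis
\[
x_1,\ x_2,\qquad z_{11},\ z_{12},\ z_{21},\ z_{22},\qquad y_1,\ y_2.
\]
We impose the following equations together with their conjugates:
\begin{equation}\label{eq:structure}
\begin{aligned}
dx_i&=0,& dy_1&=\bar x_1z_{22}+\bar x_2z_{21},\\
dz_{ij}&=x_i\bar x_j,\qquad& dy_2&=-\bar x_2z_{11}-\bar x_1z_{12}.
\end{aligned}
\end{equation}
Let $G=\mu_4\times\mu_4$, where $\mu_4$ is the group of fourth roots of unity, and let $(\zeta_1,\zeta_2)\in G$ act by
\begin{equation}\label{eq:action}
x_i\longmapsto\zeta_ix_i,\qquad z_{ij}\longmapsto\zeta_i\zeta_j^{-1}z_{ij},\qquad y_i\longmapsto\zeta_i^{-1}y_i.
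\end{equation}

\begin{Lem}\label{lem:algebra}
The equations \eqref{eq:structure} define a nilpotent Lie algebra with an integrable complex structure, on which $G$ acts by holomorphic automorphisms. Every $(0,1)$-form on $\fn$ is $\dbar$-closed. The form
\[
\sigma_0=x_1y_1+x_2y_2+z_{11}z_{22}+z_{12}z_{21}
\]
is closed, nondegenerate and $G$-invariant.
\end{Lem}

\begin{proof}
Clearly $d^2z_{ij}=0$, while
\[
d^2y_1=x_2(\bar x_1\bar x_2+\bar x_2\bar x_1)=0,\qquad
d^2y_2=-x_1(\bar x_2\bar x_1+\bar x_1\bar x_2)=0.
\]
This is the Jacobi identity. The equations are triangular, so $\fn$ is nilpotent. Their right sides have type $(1,1)$, so the complex structure is integrable and $\dbar$ vanishes on $(0,1)$-forms. Both sides of each equation transform by the same character of $G$. Finally,
\begin{equation}\label{eq:four}
\begin{aligned}
d(x_1y_1)&=-x_1\bar x_1z_{22}-x_1\bar x_2z_{21},\qquad&
d(z_{11}z_{22})&=x_1\bar x_1z_{22}-x_2\bar x_2z_{11},\\
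d(x_2y_2)&=x_2\bar x_2z_{11}+x_2\bar x_1z_{12},&
d(z_{12}z_{21})&=x_1\bar x_2z_{21}-x_2\bar x_1z_{12}.
\end{aligned}
\end{equation}
These four forms sum to zero. The other properties of $\sigma_0$ are visible from its definition.
\end{proof}

\subsection{The quotient}

The real and imaginary parts of the eight forms are a basis of $\fn^*$ with rational structure constants, and $G$ permutes this basis up to sign. We use the dual basis to define $\fn_\Q$, and put $N=\exp\fn$.

Since $x_i\bar x_i$ is purely imaginary, the forms $\operatorname{Re}z_{11}$ and $\operatorname{Re}z_{22}$ are closed. They integrate to a $G$-invariant homomorphism
\[
\theta=(\theta_1,\theta_2)\colon N\longrightarrow\R^2.
\]
Let $A_1,A_2\in\fn$ be the basis vectors dual to these two forms. They are fixed by $G$. They also commute, because every term on the right side of \eqref{eq:structure} contains a factor $\bar x_j$. The other fourteen basis vectors span a $G$-stable $\Z$-lattice $\Lambda'$ in the Lie algebra of $\ker\theta$.

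Choose $m$ so divisible that $\Gamma'=\exp(m\Lambda')$ is a lattice in $\ker\theta$ and the unipotent operators $\exp(m\ad A_i)$ preserve $\Lambda'$. Let $k_1,k_2$ generate the two factors of $G$, and put
\[
\gamma_i=\exp(mA_i)\,k_i\in N\rtimes G,\qquad \Gamma=\Gamma'\rtimes\langle\gamma_1,\gamma_2\rangle\simeq\Gamma'\rtimes\Z^2.
\]
Here $\gamma_1$ and $\gamma_2$ commute and normalize $\Gamma'$. The group $N\rtimes G$ acts holomorphically on $N$, by left translations and automorphisms, and preserves $\sigma_0$.

The action of $\Gamma$ is free. Indeed, $\Gamma'$ acts by left translations, and an element of $\Gamma'\gamma_1^a\gamma_2^b$ translates $\theta$ by $(ma,mb)$. The subgroup $\Gamma\cap N=\Gamma'\rtimes\langle\gamma_1^4,\gamma_2^4\rangle$ is a lattice in $N$, with quotient $\Gamma/(\Gamma\cap N)\simeq G$. Therefore
\[
M=(\Gamma\cap N)\backslash N,\qquad R=\Gamma\backslash N=M/G
\]
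are compact holomorphic symplectic manifolds of dimension eight. The deck group $G$ acts on the left-invariant forms of $M$ by \eqref{eq:action}.

The ideals $\{x_i=z_{ij}=0\}\subset\{x_i=0\}$ of $\fn$ satisfy the hypothesis of Theorem~\ref{thm:invariant}. They give holomorphic principal torus bundles
\begin{equation}\label{eq:tower}
M\longrightarrow M_2\longrightarrow M_1,
\end{equation}
with fibers of dimensions two and four, over a two-dimensional torus $M_1$.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We have $H^q(R,\Omega_R^p)=H^q(M,\Omega_M^p)^G$. By Theorem~\ref{thm:invariant} and averaging over $G$, this group is computed by the complex $(\Lambda^{p,\bullet}\fn^*)^G$.

The forms $z_{11},z_{22}$ are $G$-invariant, whereas $x_1,x_2,y_1,y_2,z_{12},z_{21}$ transform by six distinct nontrivial characters. Since $\dbar z_{11}$ and $\dbar z_{22}$ are independent, $h^{1,0}(R)=0$.

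The $G$-invariant $(1,1)$-forms have basis
\[
x_i\bar x_i,\qquad z_{ii}\bar z_{jj},\qquad z_{12}\bar z_{12},\qquad z_{21}\bar z_{21},\qquad y_i\bar y_i\qquad(i,j\in\{1,2\}).
\]
By Lemma~\ref{lem:algebra}, the operator $\dbar$ sends the last eight of these ten forms to
\[
x_i\bar x_i\bar z_{jj},\qquad x_1\bar x_2\bar z_{12},\qquad x_2\bar x_1\bar z_{21},\qquad (dy_i)\,\bar y_i.
\]
These are nonzero and have no monomial in common, so they are independent. Thus the $\dbar$-closed forms are spanned by $x_i\bar x_i=\dbar z_{ii}$, and $h^{1,1}(R)=0$.

The $G$-invariant $(2,0)$-forms are spanned by the four summands of $\sigma_0$. Their differentials \eqref{eq:four} have type $(2,1)$, and up to a scalar the only relation among them is that their sum vanishes. Hence $h^{2,0}(R)=1$. Finally $T_R\simeq\Omega^1_R$, so $H^1(R,T_R)=0$.
\end{proof}

\section{Flat bundles over the rigid manifold}\label{sec:bundles}

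We now use $R$ as a base. We show that suitable flat line bundles on $R$ have no cohomology. It follows that neither the base nor the twisting of the bundle contributes to the deformations of the total spaces considered here.

Let $\nu\colon\Gamma\to\Z$ be the homomorphism with $\nu(\gamma_1)=1$ which vanishes on $\Gamma'$ and on $\gamma_2$. On $\Gamma\cap N$ it equals $\theta_1/m$. For $\chi\in\C^\times$, let $L_\chi$ be the flat holomorphic line bundle on $R$ with holonomy $\chi^\nu$. We call $\chi$ \emph{admissible} if it is algebraic and is not a root of unity.

\begin{Lem}\label{lem:vanishing}
If $\chi$ is admissible, then $H^q(R,\Omega_R^p\otimes L_\chi)=0$ for all $p$ and $q$.
\end{Lem}

\begin{proof}
Pullback to the finite cover $M$ is injective on cohomology. By \eqref{eq:structure}, the subbundles of $\Omega^1_M$ spanned by the $x_i$, and by the $x_i$ and $z_{ij}$, are holomorphic and define a filtration with trivial quotients. So $\Omega^p_M$ is an iterated extension of trivial bundles, and we may assume $p=0$.

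The pullback of $L_\chi$ to $M$ comes from a flat bundle $L$ on the manifold $M_2$ of \eqref{eq:tower}. The direct images of $\cO_M$ on $M_2$ are trivial bundles in every degree, because translations act trivially on the cohomology of a torus. By the Leray spectral sequence, it suffices to prove $H^\bullet(M_2,L)=0$. For the same reason it suffices to show that $L$ has no cohomology on the fibers of $M_2\to M_1$.

Such a fiber is a torus $\C^4/\Lambda$ with linear coordinates $z_{ij}$, where $\Lambda$ is commensurable with $\Z[\sqrt{-1}]^4$. The holonomy of $L$ on it is $\lambda\mapsto\chi^{\operatorname{Re}z_{11}(\lambda)/m}$. A flat line bundle on a complex torus has no cohomology unless it is holomorphically trivial. In the latter case there is a $\C$-linear form $\ell$ on $\C^4$ with
\[
e^{\ell(\lambda)}=\chi^{\operatorname{Re}z_{11}(\lambda)/m}\qquad(\lambda\in\Lambda).
\]
Let $\lambda$ have $z_{11}$-coordinate $km$ and all other coordinates zero, where $k>0$ is an integer such that $\lambda$ and $\sqrt{-1}\,\lambda$ lie in $\Lambda$. Evaluating at $\sqrt{-1}\,\lambda$ gives $\ell(\lambda)=2\pi j$ for some $j\in\Z$. Evaluating at $\lambda$ gives $\chi^k=e^{2\pi j}$. Since $e^\pi$ is transcendental by Gelfond's theorem \cite[Chapter~2]{Baker}, we must have $j=0$. Then $\chi$ is a root of unity, a contradiction.
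\end{proof}

Let $F$ be a connected compact complex manifold and let $g$ be an automorphism of $F$. Let $\gamma\in\Gamma$ act on $F$ by $g^{\nu(\gamma)}$, and put
\[
\pi\colon X=\Gamma\backslash(N\times F)\longrightarrow R.
\]
If $g$ preserves a holomorphic symplectic form $\sigma_F$, then $\sigma_0+\sigma_F$ descends to a holomorphic symplectic form on $X$.

\begin{Prop}\label{prop:suspension}
Let $\cI\subset\KS(F)$ be a finite-dimensional $g$-stable differential graded Lie subalgebra whose inclusion is a quasi-isomorphism. Assume that:
\begin{enumerate}
\item $g$ is diagonalizable on $\cI$ and on $H^1(F,\cO_F)$;
\item its eigenvalues on $\cI^0$ and on $H^1(F,\cO_F)$ are admissible;
\item each of its eigenvalues on $\cI^1$ is admissible or equal to one.
\end{enumerate}
Let $\cL\subset\cI$ be the subalgebra of $g$-invariants. Then $H^0(X,T_X)=0$. If $\MC_\cL$ is represented by a germ $(Y,y)$, then $\Kur(X)\simeq(Y,y)$.
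\end{Prop}

\begin{proof}
By (1), $H^q(\cL)=H^q(F,T_F)^g$ for all $q$, and by (2), $\cL^0=0$. An element of $\cL$ defines a $\Gamma$-invariant vector-valued form on $N\times F$. This gives a morphism of differential graded Lie algebras $j\colon\cL\to\KS(X)$.

The product structure induces a holomorphic splitting $T_X=\pi^*T_R\oplus T_{X/R}$. Restriction to a fiber, followed by the second projection, gives maps
\[
\rho\colon H^q(X,T_X)\longrightarrow H^q(F,T_F).
\]
The composite $\rho\circ j$ is the inclusion of $H^q(F,T_F)^g$. Hence $j$ is injective on cohomology in every degree.

For a vector space $W$ with an action of $g$, let $\underline W$ be the associated flat holomorphic bundle on $R$. Then
\[
\mathrm R^q\pi_*T_X\simeq\bigl(T_R\otimes\underline{H^q(F,\cO_F)}\bigr)\oplus\underline{H^q(F,T_F)}.
\]
For $q=0$ this is the sum of $T_R$ and of bundles $L_\chi$ with $\chi$ admissible. Since $T_R\simeq\Omega_R^1$, Theorem~\ref{thm:rigid} and Lemma~\ref{lem:vanishing} give
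\[
H^0(R,\pi_*T_X)=H^1(R,\pi_*T_X)=0.
\]
For $q=1$ it is the sum of the trivial bundle with fiber $H^1(F,T_F)^g$ and of bundles $L_\chi$ and $T_R\otimes L_\chi$ with $\chi$ admissible. Hence
\[
H^0(R,\mathrm R^1\pi_*T_X)=H^1(F,T_F)^g.
\]
The Leray spectral sequence now shows that $H^0(X,T_X)=0$ and $\dim H^1(X,T_X)\le\dim H^1(\cL)$. Thus $j$ is bijective on $H^0$ and $H^1$, and Lemma~\ref{lem:comparison} applies.
\end{proof}

\section{Nilmanifolds from graded Lie algebras}\label{sec:graded}

In this section we construct the fibers $F$ and reduce Theorem~\ref{thm:main} to a problem about Lie algebras. All gradings are by $\Z$, and we refer to the degree as the \emph{weight}. We write $\Hom_0$ for weight-preserving linear maps. A \emph{graded symplectic form} on a graded Lie algebra is a closed nondegenerate two-form for which the components of weights $w$ and $w'$ are orthogonal unless $w+w'=0$.

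\begin{Def}\label{def:pair}
Let $k\subset\C$ be a number field. A \emph{symplectic pair} over $k$ is a finite-dimensional graded nilpotent Lie algebra $\fh=\fa\ltimes\fb$ over $k$, where $\fa$ is a graded subalgebra and $\fb$ is a graded ideal, such that:
\begin{enumerate}
\item the weight zero does not occur in $\fh$;
\item $\fa$ and $\fb$ carry graded symplectic forms $\omega_\fa$ and $\omega_\fb$, and $\omega_\fb$ is invariant under $\fa$;
\item $\Hom_0(\fb/[\fb,\fb],\fa)=0$.
\end{enumerate}
Its \emph{scheme of complements} $Y(\fa,\fb)$ is the closed subscheme of the affine space $\Hom_0(\fa,\fb)$ defined by
\begin{equation}\label{eq:crossed}
\varphi([a,a'])=[a,\varphi(a')]+[\varphi(a),a']+[\varphi(a),\varphi(a')]\qquad(a,a'\in\fa).
\end{equation}
\end{Def}

Equation \eqref{eq:crossed} says that the graph of $\varphi$ is a subalgebra of $\fh$. We will apply restriction of scalars to $\fh$, and a unit with the following property will keep the resulting conjugates of $\fh$ apart.

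\begin{Lem}\label{lem:unit}
There are a finite Galois extension $E$ of $\Q$, with $k\subset E\subset\C$ and $E\not\subset\R$, and a unit $u\in\cO_E^\times$ with the following property. If $\tau\ne\tau'$ are elements of $\operatorname{Gal}(E/\Q)$ and $\tau(u)^w\tau'(u)^{w'}$ is a root of unity, with $w,w'\in\Z$, then $w=w'=0$.
\end{Lem}

\begin{proof}
Let $E$ be a finite Galois extension of $\Q$ containing $k$ and the roots of $s^3-2$. Let $\Sigma$ be its Galois group and let $c\in\Sigma$ be complex conjugation. The image of $c$ in $S_3$ is a transposition, so $c$ is not central. Hence $\Sigma$ acts faithfully on the set $\Sigma/\langle c\rangle$ of infinite places, which has at least three elements.

Put $W=\cO_E^\times\otimes\Q$. By Dirichlet's unit theorem, $W\otimes\R$ is the sum-zero subspace of the permutation representation on the infinite places. So $W$ is faithful, has dimension at least two, and every element of $\Sigma$ has trace at least $-1$ on it. In particular no $\tau\ne1$ acts as $\pm1$. The eigenvectors in $W$ of the elements $\tau\ne1$ therefore lie in finitely many proper subspaces. Choose $u$ whose class lies in none of them. Then the classes of $u$ and $\tau^{-1}\tau'(u)$ are linearly independent whenever $\tau\ne\tau'$, which is the assertion.
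\end{proof}

\begin{Thm}\label{thm:realization}
For every symplectic pair there is a compact holomorphic symplectic manifold $X$ with $H^0(X,T_X)=0$ and $\Kur(X)\simeq(Y(\fa,\fb)_\C^{\mathrm{an}},0)$.
\end{Thm}

\begin{proof}
Take $E,u,\Sigma,c$ as in Lemma~\ref{lem:unit} and its proof. We construct $F$ and $g$, and then apply Proposition~\ref{prop:suspension}.

\emph{The complex structure.} Regard $\ff_\Q=\fh\otimes_kE$ as a Lie algebra over $\Q$, and put $\ff=\ff_\Q\otimes_\Q\R$. Its complexification is a direct sum of ideals
\[
\ff_\C=\bigoplus_{\tau\in\Sigma}\fh^\tau,\qquad \fh^\tau=\fh\otimes_{k,\tau}\C=\fa^\tau\ltimes\fb^\tau.
\]
Complex conjugation sends $\fa^\tau$ to $\fa^{c\tau}$ and $\fb^\tau$ to $\fb^{c\tau}$. Choose a subset $\Phi\subset\Sigma\setminus\{1,c\}$ containing exactly one element of each pair $\{\tau,c\tau\}\ne\{1,c\}$, and set
\begin{equation}\label{eq:types}
\ff^{1,0}=\fb^1\oplus\fa^c\oplus\bigoplus_{\tau\in\Phi}\fh^\tau,\qquad
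\ff^{0,1}=\fa^1\oplus\fb^c\oplus\bigoplus_{\tau\in\Phi}\fh^{c\tau}.
\end{equation}
These are complementary conjugate subalgebras, so they define an invariant complex structure $J$.

Since $\fb$ is an ideal of the nilpotent algebra $\fh$, there is a central series of $\fh$ having $\fb$ as one of its terms. Each term $I$ contains $\fb$ or is contained in $\fb$, so $I=(I\cap\fa)\oplus(I\cap\fb)$. By \eqref{eq:types}, the rational ideal of $\ff$ spanned by $I\otimes_kE$ is $J$-invariant. Thus the hypothesis of Theorem~\ref{thm:invariant} holds.

\emph{The symplectic form.} Extend $\omega_\fa$ and $\omega_\fb$ to two-forms on $\fh$ with kernels $\fb$ and $\fa$, respectively. The first extension is closed because it is pulled back from $\fh/\fb$. The second is closed because $\omega_\fb$ is closed and $\fa$-invariant. Let $\omega_\fa^\tau$ and $\omega_\fb^\tau$ be the induced forms on the factor $\fh^\tau$ of $\ff_\C$. Then
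\[
\sigma_F=\omega_\fb^1+\omega_\fa^c+\sum_{\tau\in\Phi}(\omega_\fa^\tau+\omega_\fb^\tau)
\]
is closed and has kernel exactly $\ff^{0,1}$. It is therefore a holomorphic symplectic form.

\emph{The automorphism.} Let $g$ act on the component of weight $w$ of $\ff_\Q$ as multiplication by $u^w$. This is a Lie algebra automorphism, and on the component of weight $w$ of $\fh^\tau$ it is the scalar $\tau(u)^w$. It preserves \eqref{eq:types}, and it preserves $\sigma_F$ because $\omega_\fa$ and $\omega_\fb$ are graded. As $u$ is a unit, $g$ also preserves the $\cO_E$-span of a homogeneous basis of $\fh$. By \eqref{eq:lattice} we obtain a $g$-stable lattice in $\exp\ff$. The quotient $F$ is a compact holomorphic symplectic nilmanifold, and $g$ is a symplectic automorphism of it.

\emph{The eigenvalues.} Let $\cI\subset\KS(F)$ be the subalgebra of left-invariant elements. By Section~\ref{sec:prelim}, its inclusion is a quasi-isomorphism, and $H^1(F,\cO_F)$ is a subspace of $(\ff^{0,1})^*$. The action of $g$ on all these spaces is diagonalizable. Its eigenvalues on $\cI^0=\ff^{1,0}$ and on $(\ff^{0,1})^*$ have the form $\tau(u)^w$ with $w\ne0$, so they are admissible. Its eigenvalues on $\cI^1=\Hom(\ff^{0,1},\ff^{1,0})$ have the form $\tau(u)^w\tau'(u)^{-w'}$ with $w,w'\ne0$. By Lemma~\ref{lem:unit}, such a number is admissible unless $\tau=\tau'$ and $w=w'$, in which case it equals one. Thus the hypotheses (1)--(3) of Proposition~\ref{prop:suspension} hold.

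\emph{The invariant deformations.} Only the factors $\fh^1$ and $\fh^c$ meet both summands in \eqref{eq:types}. Consequently the algebra $\cL$ of $g$-invariants has
\[
\cL^1=\Hom_0(\fa^1,\fb^1)\oplus\Hom_0(\fb^c,\fa^c).
\]
By \eqref{eq:graph}, an element $(\varphi,\psi)\in\cL^1\otimes\fm_A$ lies in $\MC_\cL(A)$ if and only if the graphs of $\varphi$ and $\psi$ are subalgebras of $\fh^1\otimes A$ and $\fh^c\otimes A$. The condition on $\varphi$ is \eqref{eq:crossed}. The condition on $\psi$ is
\[
\psi([b,b'])=[\psi(b),\psi(b')]-\psi\bigl([\psi(b),b']+[b,\psi(b')]\bigr)\qquad(b,b'\in\fb^c).
\]
If $\psi$ has coefficients in $\fm_A^s$, with $s\ge1$, the right side vanishes modulo $\fm_A^{s+1}$. By Definition~\ref{def:pair}(3), $\psi$ then has coefficients in $\fm_A^{s+1}$. By induction $\psi=0$.

Hence $\MC_\cL$ is represented by the germ of $Y(\fa,\fb)_\C^{\mathrm{an}}$ at the origin. Proposition~\ref{prop:suspension} shows that $X=\Gamma\backslash(N\times F)$ has the required properties.
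\end{proof}

\section{Encoding a singularity}\label{sec:equations}

It remains to show that every germ is a scheme of complements. We first bring the equations to a normal form. We then construct $\fb$, which provides one coordinate for each variable, and $\fa$, whose relations impose the equations.

\begin{Lem}\label{lem:normal}
Let $Z$ be an affine scheme of finite type over $k$ with a $k$-point $z$. Then $(Z,z)$ is isomorphic to a closed subscheme of some $\mathbb A^n_k$, with $n\ge1$ and the origin as base point, defined by finitely many polynomials
\begin{equation}\label{eq:equations}
f_j=\sum_{i}\alpha_{ji}\,t_i+\sum_{i<l}\beta_{jil}\,t_it_l.
\end{equation}
\end{Lem}

\begin{proof}
Embed $Z$ in an affine space of positive dimension, with coordinates $s_i$, so that $z$ is the origin. The equations have no constant terms. Let $d\ge1$ bound their degrees. Introduce a variable $t_\mu$ for each monomial $\mu$ in the $s_i$ with $1\le\deg\mu\le d$, and a further variable $t'_i$ for each $i$. Impose $t'_i=t_{s_i}$, and $t_{\mu s_i}=t_\mu t'_i$ whenever $\deg\mu<d$. These equations have the required form and define a copy of the original affine space. On it, the equations of $Z$ are linear in the $t_\mu$.
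\end{proof}

Both symplectic forms will come from the following construction.

\begin{Lem}\label{lem:cotangent}
Let $V$ be a finite-dimensional module over a Lie algebra $\fg$, and let $\kappa\colon\fg\to V$ be a cocycle, so that $\kappa([y,y'])=y\kappa(y')-y'\kappa(y)$. Then
\[
\omega_\kappa(y+\xi,\,y'+\xi')=\xi'(\kappa(y))-\xi(\kappa(y'))
\]
is a closed two-form on $\fg\ltimes V^*$. If $\kappa$ is surjective, the kernel of $\omega_\kappa$ is $\ker\kappa$.
\end{Lem}

\begin{proof}
Closedness needs to be checked only on triples $y,y'\in\fg$ and $\xi\in V^*$. For these,
\[
\omega_\kappa([y,y'],\xi)+\omega_\kappa([y',\xi],y)+\omega_\kappa([\xi,y],y')
=\xi\bigl(\kappa([y,y'])+y'\kappa(y)-y\kappa(y')\bigr)=0.
\]
The description of the kernel follows from the definition.
\end{proof}

From now on we fix $Z\subset\mathbb A^n_k$ defined by \eqref{eq:equations}, and put $r=2n+1$.

\subsection{The ideal}

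Let $\hat\ft$ be the truncated Witt algebra with basis $e_2,\dots,e_{3r+2}$ and bracket
\[
[e_p,e_q]=(q-p)\,e_{p+q}.
\]
Here and below, a basis vector with index greater than $3r+2$ is zero. Put
\[
S=\{2\}\cup\{4,5,\dots,3r+2\}.
\]
The vectors $e_p$ with $p\in S$ span an ideal $\ft$, complementary to $ke_3$. Let $V$ have basis $v_q$, $q\in S$, and define
\[
e_p\,v_q=(p+q-3)\,v_{p+q},\qquad \kappa(e_p)=(p-3)\,v_p,
\]
where the second formula means $\kappa(e_3)=0$ for $p=3$. Then
\[
\begin{aligned}
e_pe_{p'}v_q-e_{p'}e_pv_q&=(p'-p)(p+p'+q-3)\,v_{p+p'+q}=[e_p,e_{p'}]\,v_q,\\
e_p\kappa(e_q)-e_q\kappa(e_p)&=(q-p)(p+q-3)\,v_{p+q}=\kappa([e_p,e_q]).
\end{aligned}
\]
Thus $V$ is a $\hat\ft$-module and $\kappa$ is a surjective cocycle with kernel $ke_3$. Put
\[
\hat\fb=\hat\ft\ltimes V^*,\qquad \fb=\ft\ltimes V^*,
\]
where $e_p$ has weight $p$ and the dual basis vector $v_q^*$ has weight $-q$.

\begin{Lem}\label{lem:b}
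The ideal $\fb\subset\hat\fb$ carries a graded symplectic form invariant under $\ad e_3$. No weight of $\fb/[\fb,\fb]$ is divisible by three.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:cotangent}, the form $\omega_\kappa$ on $\hat\fb$ is closed and has kernel $ke_3$. By Cartan's formula it is invariant under $\ad e_3$. Its restriction to $\fb$ is nondegenerate and pairs $e_p$ only with $v_p^*$, so it is a graded symplectic form.

The weights of $\fb$ divisible by three are $\pm p$ with $p=6,9,\dots,3r$. For these $p$, the numbers $p-2$ and $p+2$ belong to $S$, and
\[
[e_2,e_{p-2}]=(p-4)\,e_p,\qquad [e_2,v^*_{p+2}]=-(p-1)\,v_p^*.
\]
Hence $e_p$ and $v_p^*$ lie in $[\fb,\fb]$.
\end{proof}

\subsection{The subalgebra}

For $1\le i\le n$ and $1\le i<l\le n$, define integers $c_i$ and $c_{il}$ by
\[
(\ad e_3)^{r-i-1}e_{3i+3}=c_i\,e_{3r},\qquad
(\ad e_3)^{r-i-l-2}[e_{3i+3},e_{3l+3}]=c_{il}\,e_{3r}.
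\]
The exponents are nonnegative by the choice of $r$. The integers $c_i$ and $c_{il}$ are nonzero, since each bracket involved is taken between two distinct basis vectors.

Consider the free Lie algebra over $k$ on generators $a_0,\dots,a_n$, where $a_i$ has weight $3i+3$. To the polynomial $f_j$ of \eqref{eq:equations} we attach the element
\[
\rho_j=\sum_i\frac{\alpha_{ji}}{c_i}(\ad a_0)^{r-i-1}a_i
+\sum_{i<l}\frac{\beta_{jil}}{c_{il}}(\ad a_0)^{r-i-l-2}[a_i,a_l]
\]
of weight $3r$, where $i$ and $l$ range from $1$ to $n$. By construction, the substitution
\begin{equation}\label{eq:substitution}
a_0\longmapsto e_3,\qquad a_i\longmapsto t_i\,e_{3i+3}\quad(1\le i\le n)
\end{equation}
sends $\rho_j$ to $f_j(t)\,e_{3r}$. Let $\fu$ be the quotient of the free Lie algebra by the $\rho_j$ and by all elements of weight greater than $3r$.

We next enlarge $\fu$ so that its center lies in weights which do not occur in $\hat\fb$. Let $P$ be the quotient of the enveloping algebra of $\fu$ by the elements of weight greater than $3r$. It is a finite-dimensional $\fu$-module under left multiplication. It is faithful, because $\fu$ embeds in $P$ by the Poincar\'e--Birkhoff--Witt theorem. Raise all weights of $P$ by $3r+3$, and put
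\[
\fs=\fu\ltimes P,\qquad \fa=\fs\ltimes\fs^*,
\]
with the coadjoint action and the dual grading on $\fs^*$. The weights of $\fs$ are positive multiples of three. Since $P$ is faithful, the center of $\fs$ is contained in $P$.

The component of weight three of $\fa$ is $ka_0$. Let $\varepsilon\colon\fa\to k$ be the linear form with $\varepsilon(a_0)=1$ which vanishes on the other components. It factors through $\fs$, where three is the lowest weight, so it vanishes on $[\fa,\fa]$. We let $a\in\fa$ act on $\fb$ as $\varepsilon(a)\ad e_3$, and form the graded Lie algebra $\fh=\fa\ltimes\fb$.

\begin{Prop}\label{prop:universal}
The Lie algebra $\fh=\fa\ltimes\fb$ is a symplectic pair, and $(Y(\fa,\fb),0)\simeq(Z,0)$ as pointed schemes over $k$.
\end{Prop}

\begin{proof}
The weight zero does not occur in $\fh$. The part of positive weight is the subalgebra $\fs\ltimes\ft$, and the part of negative weight is the abelian ideal $\fs^*\oplus V^*$. The former raises weights, so $\fh$ is nilpotent.

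The grading derivation of $\fs$ is a bijective weight-preserving cocycle with values in the adjoint module. By Lemma~\ref{lem:cotangent} it defines a graded symplectic form on $\fa$. Lemma~\ref{lem:b} provides the invariant form on $\fb$. The same lemma gives $\Hom_0(\fb/[\fb,\fb],\fa)=0$, since all weights of $\fa$ are divisible by three. Thus $\fh$ is a symplectic pair.

Let $A$ be any commutative $k$-algebra. An element $\varphi\in\Hom_0(\fa,\fb)\otimes A$ satisfies \eqref{eq:crossed} if and only if
\[
\hat\varphi\colon\fa\longrightarrow\hat\fb\otimes A,\qquad\hat\varphi(a)=\varepsilon(a)\,e_3+\varphi(a),
\]
is a homomorphism of Lie algebras. The algebras $\fb$ and $\hat\fb$ differ only in weight three, where $\fb$ is zero. Hence the $A$-points of $Y(\fa,\fb)$ are precisely the weight-preserving homomorphisms $\hat\varphi$ with $\hat\varphi(a_0)=e_3$.

All weights of $\hat\fb$ have absolute value at most $3r+2$. Therefore such a homomorphism vanishes on $P$. The quotient $\fs^*/[\fs,\fs^*]$ is dual to the center of $\fs$, so its weights are at most $-3r-3$. As $\fs$ acts nilpotently, $\fs^*$ is generated as an $\fs$-module by homogeneous elements of these weights. It follows that $\hat\varphi$ also vanishes on $\fs^*$, and so it factors through $\fu$.

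The component of weight $3i+3$ of $\hat\fb$ is spanned by $e_{3i+3}$. Thus $\hat\varphi$ is given by \eqref{eq:substitution} for unique elements $t_1,\dots,t_n\in A$. Conversely, any such elements define a homomorphism on the free Lie algebra. It kills all elements of weight greater than $3r$, since their weights are at least $3r+3$. It therefore factors through $\fu$ if and only if $f_j(t)=0$ for every $j$. This identifies $Y(\fa,\fb)(A)$ with $Z(A)$, naturally in $A$, and $\varphi=0$ corresponds to $t=0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $Z$ by an affine neighborhood of $z$. The pointed scheme $(Z,z)$ is then defined over a number field $k\subset\C$. By Lemma~\ref{lem:normal} and Proposition~\ref{prop:universal}, it is the scheme of complements of a symplectic pair over $k$, with the origin as base point. Theorem~\ref{thm:realization} gives the manifold $X$.
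\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:artin}]
Apply Theorem~\ref{thm:main} to $Z=\Spec A$. The Kuranishi space of $X$ has a single point, so $X$ is rigid. Its Zariski tangent space is $H^1(X,T_X)$, and this is nonzero if $A\ne\Qbar$.
\end{proof}

\begin{Rem}\label{rem:countable}
There are only countably many rigid compact complex manifolds up to isomorphism. Indeed, there are countably many closed smooth manifolds, the space of complex structures on each is second countable, and by Kuranishi's theorem the isomorphism class of a rigid structure is open in it. On the other hand, the algebras $\C[s,t]/\bigl((f)+(s,t)^5\bigr)$, with $f$ a nonzero binary quartic, fall into uncountably many isomorphism classes. Hence Theorem~\ref{thm:main} and Corollary~\ref{cor:artin} are false with $\C$ in place of $\Qbar$, even if $X$ is allowed to be an arbitrary compact complex manifold.
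\end{Rem}

\begin{thebibliography}{BFLT25}

\bibitem[ACRT18]{ACRT}
B.~Anthes, A.~Cattaneo, S.~Rollenske and A.~Tomassini, \emph{$\partial\bar\partial$-complex symplectic and Calabi--Yau manifolds: Albanese map, deformations and period maps}, Ann. Global Anal. Geom. \textbf{54} (2018), 377--398.

\bibitem[Art68]{Artin}
M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem[Bak75]{Baker}
A.~Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem[BC18]{BC}
I.~Bauer and F.~Catanese, \emph{On rigid compact complex surfaces and manifolds}, Adv. Math. \textbf{333} (2018), 620--669.

\bibitem[BP21]{BP}
I.~Bauer and R.~Pignatelli, \emph{Rigid but not infinitesimally rigid compact complex manifolds}, Duke Math. J. \textbf{170} (2021), 1757--1780.

\bibitem[BFLT25]{BFLT}
G.~Bazzoni, M.~Freibert, A.~Latorre and N.~Tardini, \emph{Complex symplectic structures: deformations and cohomology}, arXiv:2507.03940.

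\bibitem[Bog78]{Bogomolov1978}
F.~A. Bogomolov, \emph{Hamiltonian K\"ahler manifolds}, Dokl. Akad. Nauk SSSR \textbf{243} (1978), 1101--1104.

\bibitem[BBP20]{BBP}
C.~B\"ohning, H.-C. Graf von Bothmer and R.~Pignatelli, \emph{A rigid, not infinitesimally rigid surface with $K$ ample}, arXiv:2010.14371.

\bibitem[CF01]{CF}
S.~Console and A.~Fino, \emph{Dolbeault cohomology of compact nilmanifolds}, Transform. Groups \textbf{6} (2001), 111--124.

\bibitem[CFGU00]{CFGU}
L.~A. Cordero, M.~Fern\'andez, A.~Gray and L.~Ugarte, \emph{Compact nilmanifolds with nilpotent complex structures: Dolbeault cohomology}, Trans. Amer. Math. Soc. \textbf{352} (2000), 5405--5433.

\bibitem[GM88]{GM1988}
W.~M. Goldman and J.~J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES \textbf{67} (1988), 43--96.

\bibitem[GM90]{GM1990}
W.~M. Goldman and J.~J. Millson, \emph{The homotopy invariance of the Kuranishi space}, Illinois J. Math. \textbf{34} (1990), 337--367.

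\bibitem[KRO26]{KRO}
N.~Kurnosov and \'A.~D. R\'ios Ortiz, \emph{Hodge theory and topology of Bogomolov--Guan manifolds}, arXiv:2611.01210.

\bibitem[KV19]{KV}
N.~Kurnosov and M.~Verbitsky, \emph{Deformations and BBF form on non-K\"ahler holomorphically symplectic manifolds}, arXiv:1908.05258.

\bibitem[Lau03]{Lauret}
J.~Lauret, \emph{Examples of Anosov diffeomorphisms}, J. Algebra \textbf{262} (2003), 201--209.

\bibitem[MR91]{MR}
A.~Medina and P.~Revoy, \emph{Groupes de Lie \`a structure symplectique invariante}, in: Symplectic geometry, groupoids, and integrable systems, Math. Sci. Res. Inst. Publ. 20, Springer, 1991, 247--266.

\bibitem[MK71]{MK}
J.~Morrow and K.~Kodaira, \emph{Complex manifolds}, Holt, Rinehart and Winston, 1971.

\bibitem[Rol09]{Rollenske2009}
S.~Rollenske, \emph{Lie-algebra Dolbeault cohomology and small deformations of nilmanifolds}, J. Lond. Math. Soc. \textbf{79} (2009), 346--362.

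\bibitem[Rol11]{Rollenske2011}
S.~Rollenske, \emph{The Kuranishi space of complex parallelisable nilmanifolds}, J. Eur. Math. Soc. \textbf{13} (2011), 513--531.

\bibitem[Vak06]{Vakil}
R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
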